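\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\sa}{\mathsf{a}}\newcommand{\sbb}{\mathsf{b}}\newcommand{\scc}{\mathsf{c}}
\newcommand{\sr}{\mathsf{r}}\newcommand{\spp}{\mathsf{p}}\newcommand{\su}{\mathsf{u}}\newcommand{\sz}{\mathsf{z}}
\allowdisplaybreaks
\begin{document}

\title{Finite Wiretap and Gelfand-Pinsker Multiple-Access Channels Whose Capacities Are Non-Computable Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A single discrete memoryless wiretap channel with a cooperative jammer is constructed whose secrecy-capacity is a non-computable real number. The channel has finite alphabets and rational transition probabilities, yet the digits of its capacity suffice to solve the halting problem. The same number is the largest rate of the cognitive user when the channel is operated as a cognitive wiretap multiple-access channel (MAC). The capacity problem for that model therefore has no finite-letter solution, even if the formula may be tailored to one channel. The construction also yields a two-user wiretap MAC whose sum secrecy-capacity is non-computable under every criterion from weak secrecy to perfect secrecy with stealth, and an analogous Gelfand-Pinsker MAC with a non-computable sum-capacity. All three capacities are determined exactly. The converses use the polynomial Freiman-Ruzsa theorem to show that codes which merely permute coordinates are optimal. The optimization over permutations is then made to contain all the undecidable subgroup tests of Bowen, Chapman, Lubotzky and Vidick at once.
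\end{abstract}

\section{Introduction}

The secrecy-capacity of the wiretap channel \cite{Wyner,CK} and the capacity of the Gelfand-Pinsker (GP) channel \cite{GP} both have the form
\begin{equation}
\max\big[I(U;Y)-I(U;Z)\big],\label{eq:classic}
\end{equation}
where $U$ has a bounded alphabet. Goldfeld and Permuter \cite{GoPe} explained this resemblance by turning the eavesdropper's observation into a channel state, and used solved GP problems to settle new wiretap broadcast problems. They proposed multiple-access channels (MACs) as the next step. Their specific target was the cognitive wiretap MAC (WT-MAC) \cite{SY}, which is open although the cognitive GP-MAC has a single-letter solution \cite{SSV}. The ordinary WT-MAC \cite{TY}, the wiretap channel with a cooperative jammer \cite{TLSP}, and the GP-MAC with two independent states \cite{PZ} have also resisted a general solution.

A formula like \eqref{eq:classic} can be evaluated to any precision. This remains true with more auxiliary variables, or with blocks of any fixed length. A minimal hope is therefore that the capacity of each finite memoryless channel with rational parameters is a computable number.

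\subsection{The Result and its Implications}

This paper shows that the hope fails in each of the four open models above. We define one real number $\eta$ that is Turing equivalent to the halting problem. We then give three two-user channels, with finite alphabets and rational transition probabilities, whose capacities are exactly
\begin{equation}
C=c-\beta\eta,\qquad c,\beta\in\mathbb{Q},\quad\beta>0.\label{eq:form}
\end{equation}

This is stronger than the absence of an algorithm that takes a channel as input and approximates its capacity. Such a statement would still allow every individual channel to have a finite-letter formula, with a number of letters that depends on the channel in an unknown way. Here the channel is fixed. No finite-letter formula gives its capacity, and every effectively generated family of converse bounds stays a positive distance away from it.

The main difficulty is exactness. Every interval contains computable numbers, so a reduction with any fixed additive error says nothing about a single channel. At each stage we must show that the cost of departing from the intended code structure is at least linear in the size of the departure, and exceeds whatever the departure gains.

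\subsection{Structured Codes and Computability in Information Theory}

The view that a capacity formula should be computable is discussed by K\"orner \cite{Korner}. Particular single-letter regions are known to fail. K\"orner and Marton \cite{KM} showed that two encoders can gain by using the same linear code. This idea was applied to the GP-MAC in \cite{PZ} and to cooperative jamming in \cite{HY}, and our direct proofs use it too. Recently, Marton's broadcast region was shown to be suboptimal \cite{HLL}. These results leave room for better formulas.

Non-computability is known for channels with memory \cite{EP}. For noiseless networks and conditional information inequalities, exact decision problems are undecidable \cite{Li,KY}. A restricted entanglement-assisted zero-error capacity of quantum channels is also uncomputable \cite{BMZ}. These results concern infinite families of instances. Individual channels with a non-computable capacity are known for colored Gaussian noise \cite{BGSP}, where the hardness is placed in the noise spectrum. To the best of our knowledge, no such example was known among finite memoryless channels with rational parameters.

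We use three substantial results as black boxes. The source of hardness is the undecidability of subgroup tests \cite{BCLV,BCV}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP}. The polynomial Freiman-Ruzsa theorem \cite{GGMT} reduces general codes to linear ones. The robust form of Arrow's theorem \cite{Kalai,FKN} is used to reduce linear codes to permutations. Placing infinitely many computations in one system, at geometrically decreasing densities, is an idea from tilings \cite{Rob,HM} and Hamiltonian complexity \cite{AI,WC}.

\subsection{Organization}

Section~\ref{sec:prelim} collects notation and the cited results, and Section~\ref{sec:setup} defines the channel models. Section~\ref{sec:constr} builds a random matrix that is common to all our channels. Section~\ref{sec:results} states the capacity results, Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:concl} lists the questions that remain.

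\section{Notations and Preliminaries}\label{sec:prelim}

Entropies are in bits and $[n]=\{1,\ldots,n\}$. Vectors and matrices are over $\FF$, and $L[I,J]$ is the submatrix of $L$ with rows $I$ and columns $J$. An \emph{$\alpha$-random set} contains each element independently with probability $\alpha$. An \emph{action} assigns a permutation of a nonempty finite set to each of finitely many generators. Words in the generators and their inverses then act by composition.

A real number is \emph{computable} if an algorithm approximates it to any requested precision. It is \emph{upper} (\emph{lower}) \emph{semicomputable} if it is the infimum (supremum) of a computable sequence of rationals. A number with both properties is computable.

The first lemma is a standard consequence of submodularity; see \cite{Han}.

\begin{lemma}[Random Subsets]\label{lem:han}
Let $U=(U_1,\ldots,U_m)$ and let $T$ be an independent $\alpha$-random subset of $[m]$. Then $H(U_T|T)$ is concave in $\alpha$, and so is at least $\alpha H(U)$. In particular, if $I$ and $J$ are independent $\alpha$- and $\alpha'$-random sets, then $\EE\rk L[I,J]$ is concave in each of $\alpha,\alpha'$ and is at least $\alpha\alpha'\rk L$.
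\end{lemma}

For independent $V_1,V_2$ in $\FF^m$, let $d[V_1;V_2]=H(V_1+V_2)-\frac12H(V_1)-\frac12H(V_2)$.

\begin{lemma}[Polynomial Freiman-Ruzsa {\cite[Theorem 1.8]{GGMT}}]\label{lem:pfr}
There is a subspace $\mathcal{C}$ such that $d[V_1;U_\mathcal{C}]+d[V_2;U_\mathcal{C}]\le 11\,d[V_1;V_2]$, where $U_\mathcal{C}$ is uniform on $\mathcal{C}$.
\end{lemma}

Since $H(V+U_\mathcal{C})=H(V\bmod\mathcal{C})+\dim\mathcal{C}\geq H(V)$, both $H(V\bmod\mathcal{C})$ and $|H(V)-\dim\mathcal{C}|$ are at most $2d[V;U_\mathcal{C}]$.

\begin{lemma}[Robust Arrow Theorem \cite{Kalai,FKN}; {\cite[Section 2.5]{OD}}]\label{lem:arrow}
Let each element of $[N]$ independently choose its membership in $(J_1,J_2,J_3)$ uniformly from the six non-constant patterns. Let $f$ be a Boolean function of subsets of $[N]$ with $\mathbb{P}\big(f(J_1)=f(J_2)=f(J_3)\big)=\epsilon$. Then, for some $j$, the function $f$ agrees with $1\{j\in J\}$ or with $1\{j\notin J\}$ on all but an $O(\epsilon)$ fraction of the sets $J$. The implied constant is absolute.
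\end{lemma}

\begin{lemma}[Subgroup Tests \cite{BCLV,BCV}]\label{lem:bclv}
From a Turing machine $\mathsf{M}$ one can compute a finite set of generators and a Boolean combination $\psi_\mathsf{M}(x)$ of statements ``the word $w$ fixes $x$'' such that:
\begin{enumerate}
\item If $\mathsf{M}$ halts, then $\psi_\mathsf{M}$ holds at every point of some action.
\item Otherwise, there is a $\lambda>0$ such that $\psi_\mathsf{M}$ fails on at least a $\lambda$ fraction of the points of every action.
\end{enumerate}
\end{lemma}

In the terminology of \cite{BCLV}, $\psi_\mathsf{M}$ is the conjunction of the challenges of a test. This test has a perfect finitely described strategy in the first case, and sofic value less than $1$ in the second. It is obtained by applying the correspondence between games and tests in \cite{BCLV} to the games of \cite[Theorem 1.1]{BCV}.

\section{Problem Setup}\label{sec:setup}

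\subsection{Wiretap Multiple-Access Channels}

A WT-MAC is a memoryless channel $p_{Y,Z|X_1,X_2}$ with finite alphabets. The receiver observes $Y$ and the eavesdropper observes $Z$.

\begin{definition}[WT-MAC Code]
The messages $M_j$, $j=1,2$, are independent and uniform on $[\lceil2^{nR_j}\rceil]$. Encoder $j$ produces $X_j^n$ from $M_j$ and its own private randomness. In a \emph{cognitive} code, Encoder 1 also observes $M_2$. The receiver estimates both messages from $Y^n$.
\end{definition}

\begin{definition}[Secrecy-Capacities]
A rate pair is achievable if a sequence of codes has vanishing error probability and meets the chosen secrecy criterion. \emph{Weak secrecy} requires $I(M_1,M_2;Z^n)=o(n)$, and \emph{strong secrecy} requires $I(M_1,M_2;Z^n)\to0$. \emph{Perfect secrecy with stealth} requires that $Z^n$ have one fixed product law $q_Z^n$ given every message pair. The suprema of $R_1$ and of $R_1+R_2$ over achievable pairs are denoted by $C_1$ and $C_\Sigma$.
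\end{definition}

When $R_2=0$, Encoder 2 is a \emph{cooperative jammer} and cognition plays no role.

\subsection{Gelfand-Pinsker Multiple-Access Channels}

A GP-MAC is a memoryless MAC driven by two independent i.i.d.\ state sequences. Encoder $j$ knows its own message and, non-causally, the $j$-th state sequence. The receiver knows neither state sequence. The sum-capacity is the supremum of $R_1+R_2$ attainable with vanishing error probability.

\section{From Computations to a Random Matrix}\label{sec:constr}

We encode $\eta$ first in a local rule, then in a system of permutation equations, and finally in the expected rank of a random matrix. The propositions of this section are proved in Section~\ref{sec:proofs}.

\subsection{A Universal Local Rule}

A \emph{local rule} consists of finitely many generators, a finite set of colors of which some are called \emph{bad}, and a finite set $\mathcal{K}$ of words containing the empty word. A \emph{configuration} is an action on $[n]$ together with a coloring of $[n]$. The \emph{pattern} at $i$ lists the colors of $w(i)$ for $w\in\mathcal{K}$. For each pattern, the rule either forbids it or names finitely many words that must fix $i$. We write $\mathrm{bad}$ for the number of points with a bad color, and $\mathrm{viol}$ for the number of points at which the rule is violated.

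\begin{proposition}[Universal Rule]\label{prop:rule}
There are a local rule and an upper semicomputable number $\eta$, Turing equivalent to the halting problem, such that every configuration satisfies $\mathrm{bad}+4\,\mathrm{viol}\ge n\eta$. Moreover, some sequence of configurations has $\mathrm{bad}/n\to\eta$ and $\mathrm{viol}/n\to0$.
\end{proposition}

\subsection{Permutation Equations}

Let $\Omega=[n]\times\{0,1,2\}$, and call the second coordinate the \emph{sheet}. A \emph{constant} is a permutation of $\{0,1,2\}$ acting on the sheet. We consider two kinds of equations in unknown permutations $\pi_1,\ldots,\pi_d$ of $\Omega$:
\begin{itemize}
\item[(E1)] $c_m\pi_{j_m}^{\pm1}\cdots c_1\pi_{j_1}^{\pm1}=\mathrm{id}$, where the $c$'s are constants and $j_1,\ldots,j_m$ are distinct. Its \emph{length} is $m$.
\item[(E2)] $\pi_j$ fixes every point of a given sheet. Its length is $1$.
\end{itemize}
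Let $\mathrm{fail}$ be the number of pairs (equation, point) at which an equation fails. Let $\mathrm{two}$ be the number of 2-cycles of $\pi_1$.

\begin{proposition}[Universal Equations]\label{prop:eq}
There are a finite system of equations and a constant $K$ such that $\mathrm{two}+K\,\mathrm{fail}\ge n\eta$ for every $n$ and every assignment. Moreover, some sequence of assignments has $\pi_1^2=\mathrm{id}$, $\mathrm{two}/n\to\eta$ and $\mathrm{fail}/n\to0$.
\end{proposition}

\subsection{The Probe}

Number the equations of Proposition~\ref{prop:eq} by $1,\ldots,\ell$, where $\ell\ge2$, and add $\pi_1=\mathrm{id}$ as equation $0$. Put $k=3d(\ell+1)$. The coordinates of $V=(A,B)\in\FF^k\times\FF^k$ are called \emph{ports}. They are grouped into \emph{bundles}: for each $j\in[d]$ and each sheet there is one $A$-bundle and one $B$-bundle of \emph{type} $j$. The ports of a bundle are numbered $0,\ldots,\ell$.

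Two kinds of \emph{links} join pairs of ports.
\begin{enumerate}
\item In every bundle, the $r$-th \emph{tie} joins ports $r-1$ and $r$, for $r\in[\ell]$.
\item The \emph{$\kappa$-links} join ports numbered $\kappa$, as prescribed by equation $\kappa$. A factor $\pi_j$ is entered through an $A$-bundle of type $j$ and exited through a $B$-bundle of type $j$; for $\pi_j^{-1}$ the roles are reversed. For (E1) and each sheet $b$, the exit bundle of the $t$-th factor on sheet $b$ is linked to the entry bundle of the cyclically next factor on sheet $c_t(b)$. For (E2), the two bundles of type $j$ on the given sheet are linked.
\end{enumerate}

Fix distinct rationals $\lambda_{j,r}\in[\frac12,1]$, and small positive rationals $\gamma$, $p$ and $\theta\le p^2$. Each port is \emph{exposed} independently with probability $\gamma$. Independently of this and of the other bundles, each bundle selects \emph{at most one} item. A bundle of type $j$ selects its $r$-th tie with probability $p\lambda_{j,r}$, each index $\kappa\ge1$ with probability $p^2$, and the index $0$ with probability $\theta$. A tie is \emph{active} if its bundle selects it. A $\kappa$-link is active if both of its bundles select $\kappa$.

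The \emph{probe} is the random matrix $\Lambda$ such that $\Lambda V$ lists the values of the exposed ports and the sums across the active links. We pad $\Lambda$ with zero rows to a fixed size, and write $r_0=\EE\rk\Lambda$, a rational number.

On $n$ letters we put $N=nk$, and $\Lambda$ then denotes $n$ independent probes, one per letter. A \emph{wiring} is an $N\times N$ permutation matrix $\Pi$. The relation $B=\Pi A$ pairs each $A$-port with a $B$-port, possibly in another letter, and each such pair is a \emph{wire}. Define
\begin{equation}
r(\Pi)=\EE\rk\big(A\mapsto\Lambda(A,\Pi A)\big),\qquad \rho=\inf_{n,\Pi}\frac{r(\Pi)}{n}.
\end{equation}

The next two propositions hold when $\gamma$ is small enough, $p$ is small enough given $\gamma$, and $\theta$ is small enough given both. We fix such values once and for all, with the additional property that $\mathbb{P}(\Lambda\ne0)\le\frac14$ in a single letter.

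\begin{proposition}[Value of the Best Wiring]\label{prop:rank}
There are rationals $\rho_0$ and $\beta>0$ such that $\rho=\rho_0+\beta\eta$.
\end{proposition}

\begin{proposition}[Optimality of Wirings]\label{prop:key}
Let $V_j=(A_j,B_j)$, $j=1,2$, take values in $\FF^N\times\FF^N$, with $V_1,V_2,\Lambda$ independent. Put $S=V_1+V_2$. If
\begin{equation}
H(A_1)\ge N-s,\qquad H(B_2)\ge N-s,\qquad H(S)\le N+s,\label{eq:hyp}
\end{equation}
then $H(\Lambda V_1|S,\Lambda)\ge n\rho-s/10$.
\end{proposition}

The only error term in Proposition~\ref{prop:key} is a small multiple of $s$. Our channels charge the encoders more than this for the slack $s$, which is why their capacities can be found exactly.

\section{New Capacity Results}\label{sec:results}

In both wiretap channels the inputs are $X_1=(A_1,B_1,E,F)$ and $X_2=(A_2,B_2)$, with every component in $\FF^k$. We write $V_j=(A_j,B_j)$ and $S=V_1+V_2$. In each use, the channel draws a probe $\Lambda$ and an independent fair bit $G$.

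\subsubsection{\underline{Cooperative Jamming and the Cognitive WT-MAC}}

Consider the channel
\begin{equation}
Y=(G,\;A_1,\;E+GB_1,\;B_2,\;F+A_2),\qquad Z=(S,\;\Lambda,\;\Lambda V_1).\label{eq:ch1}
\end{equation}

\begin{theorem}[Secrecy-Capacity with a Jammer]\label{thm:jam}
The channel \eqref{eq:ch1} has $C_1=3k-\rho$. This holds under weak and under strong secrecy, with or without cognition, and the value is approached with $R_2=0$.
\end{theorem}

\subsubsection{\underline{The WT-MAC with Stealth}}

Consider the channel
\begin{equation}
Y=(S,\;\Lambda,\;\Lambda V_1,\;E,\;F),\qquad Z=(G,\;A_1+GE,\;B_2+F).\label{eq:ch2}
\end{equation}

\begin{theorem}[WT-MAC Sum Secrecy-Capacity]\label{thm:sum}
Without cognition, the channel \eqref{eq:ch2} has $C_\Sigma=3k+r_0-\rho$. This holds under weak secrecy, under perfect secrecy with stealth, and hence under every criterion in between.
\end{theorem}

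\subsubsection{\underline{The Analogous GP-MAC}}

Set $E=F=0$ in \eqref{eq:ch2}. In the spirit of \cite{GoPe}, turn the eavesdropper's observations $A_1$ and $B_2$ into independent uniform states, known to Encoders 1 and 2, respectively. The inputs are now $B_1$ and $A_2$, and the output is $Y=(S,\Lambda,\Lambda V_1)$.

\begin{theorem}[GP-MAC Sum-Capacity]\label{thm:gp}
The sum-capacity of this GP-MAC is $k+r_0-\rho$.
\end{theorem}

\begin{corollary}[Non-Computable Capacities]\label{cor:main}
Let $C$ be any of the three capacities above.
\begin{enumerate}
\item $C$ is Turing equivalent to the halting problem. In particular, it is not computable, and it is transcendental.
\item If $u_1,u_2,\ldots$ is a computable sequence of rational upper bounds on $C$, then $\inf_i u_i>C$.
\item No algorithm, given $m$, approximates the capacity of $m$ parallel copies of the channel to within one bit.
\end{enumerate}
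\end{corollary}

\begin{IEEEproof}
By Proposition~\ref{prop:rank}, $C$ has the form \eqref{eq:form}. This gives the first claim and shows that $C$ is lower semicomputable. If the second claim failed, $C$ would also be upper semicomputable, and hence computable. The third claim holds because $m$ copies have capacity $mC$.
\end{IEEEproof}

\begin{remark}[Finite-Letter Formulas]
Take rational linear combinations of entropies of finitely many channel uses and finitely many auxiliaries with finite alphabets. Apply finitely many maxima and minima, over finite sets or over probability simplices. The result is a computable number, so no such expression equals $C$. Theorem~\ref{thm:jam} thus rules out a characterization of the cognitive WT-MAC region of the kind that \cite{SSV} gives for the cognitive GP-MAC.
\end{remark}

\begin{remark}[Interference Channels]
The phenomenon needs neither secrecy nor states. Let $\Lambda$ have $m$ rows, and consider three senders with inputs $V_1$, $V_2$ and $X_3\in\FF^{2k+m}$. Their respective receivers observe $A_1$, $B_2$ and $\big(\Lambda,X_3+(S,\Lambda V_1)\big)$. By Fano's inequality, $n$ times the sum-rate is at most
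\[
3N+nm-s-H(\Lambda V_1|S,\Lambda)+o(n),\qquad s=N-H(A_1)+H(S)-H(B_2).
\]
This $s$ satisfies \eqref{eq:hyp}. Taking $X_3$ uniform and $V_1,V_2$ uniform on the graph of a wiring $\Pi$ achieves $3k+m-r(\Pi)/n$. The sum-capacity is therefore $3k+m-\rho$.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:rule}}

\subsubsection{\underline{Tests with Three Generators}}

A \emph{literal} is a statement $w(x)=x$ or $w(x)\ne x$, where $w$ is a word in three generators $\sa,\sbb,\scc$. Its \emph{walk} from $x$ is the set of points visited as the letters of $w$ are applied in turn. Let $\varphi$ be a conjunction of clauses, each a disjunction of literals. A \emph{waiver set} for an action on $\mathcal{X}$ is a set $\mathcal{W}\subseteq\mathcal{X}$ with the following property: for each $x\notin\mathcal{W}$, every clause has a literal that is true at $x$ or whose walk from $x$ meets $\mathcal{W}$. Let $v(\varphi)\in[0,1]$ be the infimum of $|\mathcal{W}|/|\mathcal{X}|$ over actions and waiver sets. It is upper semicomputable, uniformly in $\varphi$.

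We claim that from $\mathsf{M}$ one can compute $\varphi_\mathsf{M}$ such that
\begin{equation}
v(\varphi_\mathsf{M})=0\iff \mathsf{M}\text{ halts}.\label{eq:halt}
\end{equation}
Suppose $\psi_\mathsf{M}$ has $g$ generators. Substitute $u_j=\sbb^{-j}\sa\sbb^j$, $0\le j<g$, for them. Call $x$ \emph{marked} if $\scc(x)=x$. Let $\varphi_\mathsf{M}$ be a conjunctive normal form of the following statement: one of $x,\sbb x,\ldots,\sbb^{g-1}x$ is marked, and if $x$ is marked, then $\psi_\mathsf{M}(x)$ holds and every $u_jx$ is marked.

If $\mathsf{M}$ halts, take permutations $\sigma_0,\ldots,\sigma_{g-1}$ of $\mathcal{X}$ from Lemma~\ref{lem:bclv}. On $\mathcal{X}\times\mathbb{Z}_g\times\mathbb{Z}_2$, let $\sbb$ increment the middle coordinate $j$, let $\sa$ apply $\sigma_j$ to the first coordinate, and let $\scc$ flip the last coordinate when $j\ne0$. Then $\varphi_\mathsf{M}$ holds everywhere.

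Conversely, suppose $v(\varphi_\mathsf{M})=0$. Then $\varphi_\mathsf{M}$ fails on a vanishing fraction of the points in some sequence of actions. The marked points have density at least $1/g-o(1)$, and each $u_j$ maps all but a vanishing fraction of them to marked points. Change $u_j$ on the exceptions to obtain permutations of the marked set. In the resulting actions $\psi_\mathsf{M}$ fails on a vanishing fraction, so $\mathsf{M}$ halts. This proves \eqref{eq:halt}.

\subsubsection{\underline{The Number $\eta$}}

Write a literal as the letters of $w$ in order of application, followed by $=$ or $\neq$. End each clause with $\wedge$. Fix a deterministic one-tape machine that runs forever and \emph{displays} every $\varphi_\mathsf{M}$ in turn. At a display time, one track of its tape holds exactly the formula and the head is in a special state.

Encode its configuration at time $t\ge0$ as a string $T_t$ of length $t+3$. The string begins with $\vdash$ and ends with $\dashv$, and these markers occur nowhere else. Each symbol of $T_{t+1}$, except the last, is a fixed function of the symbol of $T_t$ in the same position and its neighbors within $T_t$.

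Let $v_t=v(\varphi)$ if $\varphi$ is displayed at time $t$, and $v_t=0$ otherwise. Define
\begin{equation}
\eta=\frac18\sum_{t\ge0}2^{-t}v_t.
\end{equation}
This number is upper semicomputable, so it is computable from the halting problem. Conversely, given $\eta$, the identity $v_t=2^t\big(8\eta-\sum_{j\ne t}2^{-j}v_j\big)$ lets us approximate each $v_t$ from below. By \eqref{eq:halt} we can then enumerate the non-halting machines, and hence decide halting.

\subsubsection{\underline{The Rule}}

The generators are $\sa,\sbb,\scc$, a right move $\sr$, two parent maps $\spp_0,\spp_1$, a pointer $\su$, and a clock map $\sz$. A color consists of:
\begin{itemize}
\item a clock value in $\mathbb{Z}_8$ and a \emph{tag} in $\{1,2,3\}$;
\item a symbol of the strings $T_t$, or ``void'';
\item four bits, called \emph{side}, \emph{waived}, \emph{witness} and \emph{flag}.
\end{itemize}
A color is bad if it is waived and its symbol contains the special state.

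The requirements at a point $i$ are as follows. Only (R1) applies to void points, and $\spp$ denotes $\spp_0$ or $\spp_1$ according to the side of $i$.
\begin{itemize}
\item[(R1)] The clock of $\sz i$ is that of $i$ plus one. If the clock of $i$ is $0$, then $i,\sr i,\sr^2i$ spell $T_0$.
\item[(R2)] The maps $\sa^{\pm1},\sbb^{\pm1},\scc^{\pm1}$ preserve the symbol of $i$. The symbol of $\spp i$ is the successor symbol computed from those of $\sr^{-1}i,i,\sr i$, ignoring a neighbor beyond an end marker. If $i$ carries $\dashv$, then so does $\sr\spp i$. Otherwise, $\sr i$ has the same side and waived bits as $i$, and each of $\sa^{\pm1},\sbb^{\pm1},\scc^{\pm1},\spp$ commutes with $\sr$ at $i$.
\item[(R3)] Unless $i$ carries $\dashv$, we have $\su\sr i=\sr\mathsf{s}\su i$ if the formula track at $i$ holds a letter $\mathsf{s}$, and $\su\sr i=\sr i$ otherwise.
\item[(R4)] If $i$ is a witness and $\su i$ is not waived, then either $i$ carries $=$ and $\su i=i$, or $i$ carries $\ne$ and the tags of $i$ and $\su i$ differ.
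\item[(R5)] The flag is $0$ at $\vdash$ and is updated along $\sr$ so as to record whether the current clause has had a witness. It equals $1$ at every $\wedge$ that is not waived.
\end{itemize}
These requirements form a local rule.

\subsubsection{\underline{Lower Bound}}

A \emph{row of level $t$} is a sequence $i,\sr i,\ldots,\sr^{t+2}i$ that spells $T_t$. Because of the end markers, distinct rows are disjoint. A row is \emph{sound} if the rule holds at all its points. Let $n_t$ be the number of rows of level $t$, of which $d_t$ are unsound. Then $\sum_td_t\le\mathrm{viol}$.

By (R1), $n_0\ge n/8-\mathrm{viol}$. By (R2), the map $\spp$ sends the start of a sound row to the start of a row of the next level. Since $\spp_0$ and $\spp_1$ are injective, $n_{t+1}\ge(n_t-d_t)/2$. Hence
\begin{equation}
n_t\ge2^{-t}n_0-\sum_{j<t}2^{j-t}d_j.\label{eq:count}
\end{equation}

Fix a display time $t$. Acting on starting points, $\sa,\sbb,\scc$ define partial injections on the rows of level $t$. Extend these to permutations. On a sound row, the extended maps and their inverses agree point by point with the original ones. Let $\mathcal{W}$ consist of the unsound rows and the sound waived rows.

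We claim that $\mathcal{W}$ is a waiver set. In a row $x\notin\mathcal{W}$, every clause has a witness by (R5). By (R3) and (R4), this witness lies within a literal. Suppose that the walk of the literal avoids $\mathcal{W}$. By induction from (R3), $\su$ sends each position of the literal in $x$ to the same position of the row reached by the letters read so far. That row is not waived, so (R4) shows that the literal is true. This proves the claim.

Level $t$ therefore contains at least $v_tn_t-d_t$ bad points. Summing over $t$ and using \eqref{eq:count} and $v_t\le1$,
\[
\mathrm{bad}\ge n_0\sum_t2^{-t}v_t-2\sum_td_t\ge n\eta-4\,\mathrm{viol}.
\]

\subsubsection{\underline{Upper Bound}}

Fix $\tau$. For each display time $t\le\tau$, choose an action with a waiver set of density at most $v_t+1/\tau$. Choose $n$ so that all $n_t=2^{-t}n/8$, $t\le\tau$, are integers divisible by the sizes of these actions. Lay out $n_t$ rows of each level $t\le\tau$. They fit because $\sum_t(t+3)2^{-t}=8$. The remaining points are void, and the clock is arranged to be $0$ exactly at the starts of the rows of level $0$.

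Pair the rows of each level $t<\tau$, and send each pair to one row of the next level by $\spp_0$ and $\spp_1$. At a display time, let $\sa,\sbb,\scc$ permute the rows as disjoint copies of the chosen action, and waive the rows in the waiver set. At other times, let them act trivially and waive all rows.

Define $\su$ by (R3). It permutes the points in each position of each level, so tags can be chosen to differ at $i$ and $\su i$ whenever $\su i\ne i$. Witnesses exist by the definition of a waiver set. Extend all partial injections to permutations. Violations occur only at level $\tau$, so their density is at most $(\tau+3)2^{-\tau}$. The density of bad points is at most $\eta+1/\tau$. Letting $\tau\to\infty$ completes the proof.

\subsection{Proof of Proposition~\ref{prop:eq}}

First take the allowed patterns as new colors, and require neighboring patterns to be consistent. A pattern is bad if its color at the empty word is bad. Reading off this color turns a new configuration into an old one with no more violations. An old configuration with $o(n)$ violations gives a new one with $o(n)$ violations, and $\mathrm{bad}$ changes by $o(n)$. We may therefore assume that every requirement has one of two forms, for color classes $\mathcal{B},\mathcal{B}'$ and a word $w$:
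\[
\mathcal{B}\cap w^{-1}\mathcal{B}'=\emptyset,\qquad\text{or}\qquad w\text{ fixes each point of }\mathcal{B}.
\]

For each generator $\mathsf{s}$, introduce an unknown $\mathsf{s}^\circ$ that is required to fix sheets $1$ and $2$. It then acts as a permutation $\mathsf{s}$ on sheet $0$. For a word $w$, let $w^\circ$ be the corresponding word in these unknowns. Let $\hat w$ be the product of three conjugates of $w^\circ$ by constants, one for each sheet, so that $\hat w$ acts as $w$ on every sheet.

For each color, introduce an unknown $t$. Let $t^{bb'}$ be its conjugate by the constant that sends $0,1$ to $b,b'$. Impose
\begin{equation}
t\text{ fixes sheet }2,\qquad t\,(01)=(01)\,t,\qquad t^2=\mathrm{id},\qquad t^{01}t^{12}t^{01}=t^{02}.\label{eq:swap}
\end{equation}
The first three equations give $t(i,b)=(\sigma i,b+\chi(i))$ for $b\in\FF$, with $\sigma^2=\mathrm{id}$ and $\chi\circ\sigma=\chi$. Evaluate the fourth at $(i,1)$ if $\chi(i)=0$, and at $(i,0)$ if $\chi(i)=1$. In both cases it yields $\sigma i=i$. The solutions of \eqref{eq:swap} are thus exactly the maps $t_\mathcal{B}$ that swap sheets $0$ and $1$ over a set $\mathcal{B}\subseteq[n]$ and fix everything else.

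The requirements now translate into equations:
\begin{itemize}
\item $\mathcal{B}\cap w^{-1}\mathcal{B}'=\emptyset$ if and only if $t_\mathcal{B}^{01}$ commutes with $\hat w^{-1}t_{\mathcal{B}'}^{12}\hat w$.
\item $w$ fixes each point of $\mathcal{B}$ if and only if $w^\circ$ commutes with $t_\mathcal{B}$.
\item The color classes partition $[n]$ if and only if they are pairwise disjoint and $\prod_\mathcal{B}t_\mathcal{B}=(01)$.
\end{itemize}
We also require $\pi_1$ to be the product of the $t_\mathcal{B}$ over the bad colors. To obtain the form (E1), replace each repeated occurrence of an unknown $\pi$ by a fresh unknown $\pi'$ with $\pi'\pi^{-1}=\mathrm{id}$.

Each deduction above uses, for a given point, boundedly many instances of the equations. Since all maps are bijections, each instance is used for boundedly many points. Any assignment can therefore be changed at $O(\mathrm{fail})$ points into one that encodes a configuration. That configuration has $\mathrm{viol}=O(\mathrm{fail})$ and $\mathrm{bad}\le\mathrm{two}+O(\mathrm{fail})$. Conversely, a configuration gives an assignment with $\pi_1^2=\mathrm{id}$, $\mathrm{two}=\mathrm{bad}$ and $\mathrm{fail}=O(\mathrm{viol})$. The result follows from Proposition~\ref{prop:rule}.

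\subsection{Proof of Proposition~\ref{prop:rank}}

In this proof, implied constants depend only on the system of equations and on the $\lambda_{j,r}$.

Given $\Pi$, regard the links as edges of a multigraph on the wires. Its degree is at most $6$. A wire is exposed if one of its ports is, and this happens independently with probability $2\gamma-\gamma^2$. For a set $\mathcal{F}$ of links, let $z(\mathcal{F})$ be the expected dimension of its cycle space after all exposed wires are merged into one vertex. The rank of the probe is the number of exposed wires, plus the number of active links, minus this dimension for the active links. Hence
\[
r(\Pi)=c_0n-\nu(\Pi),\qquad\nu(\Pi)=\EE\,z(\text{active links}),
\]
where $c_0$ is rational and does not depend on $\Pi$.

Put $\mu(\mathcal{F})=\sum_{\mathcal{F}'\subseteq\mathcal{F}}(-1)^{|\mathcal{F}\setminus\mathcal{F}'|}z(\mathcal{F}')$. Since $z$ is additive over connected components, $\mu$ vanishes on disconnected sets. M\"obius inversion gives
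\begin{equation}
\nu(\Pi)=\sum_{\mathcal{F}\text{ connected}}\mathbb{P}(\text{all links of }\mathcal{F}\text{ are active})\,\mu(\mathcal{F}).\label{eq:cluster}
\end{equation}
We use three facts about this sum.
\begin{itemize}
\item The probability is $0$ if two links of $\mathcal{F}$ share a bundle. Otherwise it is the product of the individual link probabilities, each at most $p$.
\item $\mu(\mathcal{F})$ depends only on the graph $\mathcal{F}$, and $|\mu(\mathcal{F})|\le4^{|\mathcal{F}|}$. For $\mathcal{F}$ of bounded size, $\mu(\mathcal{F})$ is $1+O(\gamma)$ for a cycle and $O(\gamma)$ for a tree.
\item At most $C^m$ connected sets of $m$ links touch a given wire, for an absolute constant $C$.
\end{itemize}

\subsubsection{\underline{Regular Wirings Suffice}}

An $A$-bundle is \emph{matched} if it is wired, port by port and in order, to a $B$-bundle of the same type. A wiring is \emph{regular} if all $A$-bundles are matched. Regular wirings correspond exactly to assignments of $\pi_1,\ldots,\pi_d$.

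Suppose $\Pi$ has $u$ unmatched $A$-bundles. Rewire only these to obtain a regular $\Pi'$, and compare the terms of \eqref{eq:cluster}. Single ties, and sets avoiding the rewired wires, contribute equally for $\Pi$ and $\Pi'$.

A tie is parallel to at most one other tie, which must lie on the opposite side. Let $p_e$ be the probability of the tie $e$. Parallel pairs contribute the value of $\mu$ on a 2-cycle times
\[
\sum_{\text{pairs}}p_ep_{e'}=\frac12\sum_ep_e^2-\frac12\sum_{\text{pairs}}(p_e-p_{e'})^2-\frac12\sum_{e\text{ unpaired}}p_e^2.
\]
The last two sums vanish for $\Pi'$. If every tie of an $A$-bundle is parallel to a tie of equal probability, then the bundle is matched, because the $\lambda_{j,r}$ are distinct and consecutive ties share a port. So the parallel pairs of $\Pi$ lose at least $c_1p^2u$, for a constant $c_1>0$.

Other pairs of ties change the sum by $O(\gamma p^2u)$, and all remaining sets change it by $O(p^3u)$. For small $\gamma$ and $p$ we conclude that $\nu(\Pi')\ge\nu(\Pi)$.

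\subsubsection{\underline{The Value of a Regular Wiring}}

Let $\Pi$ be regular, and consider a connected set $\mathcal{F}$ of positive probability. It has at most one link in each bundle. Thus a tie in $\mathcal{F}$ meets at most one other link of $\mathcal{F}$. Also, links of different equations never share a wire. It follows that $\mathcal{F}$ either consists of ties in one matched pair of bundles, or is a path or cycle of $\kappa$-links for a single $\kappa$, with at most one tie attached at each end of a path.

Sets of the first kind contribute a constant multiple of $n$. The others contribute a sum over $\kappa$ and over the components of the graph formed by all $\kappa$-links.

Let equation $\kappa$ have length $m$, and let $q_\kappa$ be the probability of one of its links. Thus $q_0=\theta^2$, and $q_\kappa=p^4$ for $\kappa\geq1$. Points at which the equation holds correspond to components that are cycles of length $m$, which we call \emph{ideal}. Any other component has $jm$ links and accounts for $j$ failures, for some $j$. It is a longer cycle or, for (E2), possibly a path.

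Compare such a component with $j$ ideal cycles.
\begin{itemize}
\item Sets with fewer than $m$ of the $\kappa$-links correspond bijectively, with equal terms in \eqref{eq:cluster}.
\item Sets with exactly $m$ of them and no tie contribute $jq_\kappa^m(1+O(\gamma))$ in the ideal cycles, and $O(\gamma jq_\kappa^m)$ in the component.
\item All other sets contribute $O(pjq_\kappa^m)$.
\end{itemize}
So the component loses between $\frac12jq_\kappa^m$ and $2jq_\kappa^m$. Consequently, $r(\Pi)$ equals $n\rho_0$ plus the sum of these losses, for a rational $\rho_0$.

Every 2-cycle of $\pi_1$ causes the same rational loss $\beta\in(0,4\theta^2]$ in equation $0$. Hence
\[
r(\Pi)\ge n\rho_0+\beta\,\mathrm{two}+c_2\,\mathrm{fail},
\]
where $c_2>0$ does not depend on $\theta$. When $\pi_1^2=\mathrm{id}$, we also have $r(\Pi)\le n\rho_0+\beta\,\mathrm{two}+2\,\mathrm{fail}$. Choose $\theta$ so small that $\beta K\le c_2$. Proposition~\ref{prop:eq} then gives $\rho=\rho_0+\beta\eta$.

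\subsection{Proof of Proposition~\ref{prop:key}}

We first show that permutation matrices are, robustly, the only invertible matrices for which Lemma~\ref{lem:han} is tight.

\begin{lemma}[Rigidity of Permutation Matrices]\label{lem:rigid}
Let $L$ be an invertible $N\times N$ matrix. Let $I$ and $J$ be independent $\gamma$- and $(1-\gamma)$-random sets, where $0<\gamma\le\frac12$. If $\EE\rk L[I,J]\le\gamma(1-\gamma)N+\Delta$, then $\rk(L+\Pi)=O(\Delta/\gamma^2)$ for some permutation matrix $\Pi$. The implied constant is absolute.
\end{lemma}

\begin{IEEEproof}
By Lemma~\ref{lem:han}, the excess of the expected rank over $\alpha\alpha'N$ is nonnegative and concave in each density. So, with $I$ and $J$ uniformly random from now on,
\[
\EE\rk L[I,J]\le N/4+D,\qquad D=\Delta/(4\gamma^2).
\]

By the Laplace expansion of $\det L$, each $J$ has a row set $\Phi(J)$ such that both $L[\Phi(J),J]$ and $L[\Phi(J)^c,J^c]$ are invertible. Fix $J$ and write $\Phi=\Phi(J)$. Column operations turn $L[\Phi,J]$ into an identity matrix, and $L[\Phi^c,J]$ into a matrix $Q$ of the same rank whose columns are indexed by $\Phi$. Then
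\[
\rk L[I,J]=|I\cap\Phi|+\rk Q[I\setminus\Phi,\Phi\setminus I],
\]
whose mean over $I$ is at least $\frac12|J|+\frac14\rk Q$. Hence $\EE\rk L[\Phi(J)^c,J]\le4D$. The same argument applies to $L[\Phi(J),J^c]$. Writing $P_J$ for the diagonal projection onto $J$, we obtain
\begin{equation}
\EE\rk\big(P_{\Phi(J)}+LP_JL^{-1}\big)\le8D.\label{eq:conj}
\end{equation}

Draw $J_1,J_2,J_3$ as in Lemma~\ref{lem:arrow}. Each is uniform, and $P_{J_1}P_{J_2}P_{J_3}=0$. By \eqref{eq:conj}, $\EE|\Phi(J_1)\cap\Phi(J_2)\cap\Phi(J_3)|\le24D$. The same bound holds for the complements. Apply Lemma~\ref{lem:arrow} to $1\{i\in\Phi(J)\}$ for each $i$, and sum over $i$. This gives a map $\sigma:[N]\to[N]$ and a set $J_0$ such that $\Phi(J)$ differs from $\sigma^{-1}(J)\triangle J_0$ in $O(D)$ elements on average.

Any fixed set is the symmetric difference of two sets that are each uniformly distributed. Adding \eqref{eq:conj} for these two sets cancels $J_0$, and gives
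\begin{equation}
\rk\big(P_{\sigma^{-1}(J)}+LP_JL^{-1}\big)=O(D)\qquad\text{for every }J.\label{eq:all}
\end{equation}
Taking $J$ to be the complement of the image of $\sigma$ shows that this complement has size $O(D)$. After $O(D)$ changes, $\sigma$ is thus a permutation and \eqref{eq:all} still holds. Let $\Pi$ have ones in the positions $(i,\sigma(i))$, and put $R=\Pi^{-1}L$. By \eqref{eq:all}, $\rk R[J,J^c]=O(D)$ for every $J$.

Choose disjoint sets $I_1,I_2$ of the largest possible common size such that $R[I_1,I_2]$ is invertible. This size is $O(D)$. By maximality, the Schur complement of $R[I_1,I_2]$ is diagonal on the indices outside $I_1\cup I_2$. So $R$ differs from a diagonal matrix by a matrix of rank $O(D)$. As $R$ is invertible, this diagonal matrix has $O(D)$ zeros on its diagonal. Therefore $\rk(L+\Pi)=O(D)$.
\end{IEEEproof}

We turn to the proposition. All entropies below are conditioned on the random choices that define $\Lambda$. Implied constants are absolute, except that $O_\gamma$ may depend on $\gamma$.

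\subsubsection{\underline{Reduction to a Linear Code}}

By \eqref{eq:hyp}, $H(V_1)$ and $H(V_2)$ lie in $[N-s,N+s]$, so $d[V_1;V_2]\le2s$. Also, $H(V_1|S)=H(V_1)+H(V_2)-H(S)\ge N-3s$, while $H(V_1|A_1)$ and $H(V_2|B_2)$ are at most $2s$. Hence
\begin{equation}
H(A_1|S)\ge N-5s,\qquad H(B_1|S)=H(B_2|S)\ge N-5s.\label{eq:marg}
\end{equation}

Lemma~\ref{lem:pfr} gives a subspace $\mathcal{C}$ with $\dim\mathcal{C}=N+O(s)$ and $H(V_j\bmod\mathcal{C})=O(s)$ for $j=1,2$. By \eqref{eq:hyp}, the projections of $\mathcal{C}$ on the $A$- and $B$-coordinates have dimension $N-O(s)$. Their kernels in $\mathcal{C}$ therefore have dimension $O(s)$. A complement in $\mathcal{C}$ of the sum of these kernels is the graph of an injective linear map on a subspace. Extend this map to an invertible $L$. Then
\begin{equation}
H(B_1+LA_1)=O(s).\label{eq:lin}
\end{equation}

\subsubsection{\underline{Reduction to a Wiring}}

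Let $O_1$ be the values of the exposed ports of $V_1$, and let $O_2$ be the sums across its active links. Write $A'$ for the exposed part of $A_1$, and put $g=2\gamma-\gamma^2$. Using Lemma~\ref{lem:han} twice,
\[
H(O_1|S)\ge H(A'|S)+\gamma H(B_1|A',S)\ge\gamma(1-\gamma)H(A_1|S)+\gamma H(B_1|S).
\]
By \eqref{eq:marg} we may therefore write
\begin{equation}
H(O_1|S)=gN-10\gamma s+t,\qquad t\ge0.\label{eq:base}
\end{equation}

Given $(S,B_1+LA_1)$, the vector $A_1$ has entropy $N-O(s)$, and $O_1$ is an affine function of $A_1$. The rank of this function is $|J^c|+\rk L[I,J]$, where $I$ is the set of exposed $B$-ports and $J$ is the set of unexposed $A$-ports. Its expected rank thus exceeds $H(O_1|S)$ by at most $O(s)$. In other words,
\[
\EE\rk L[I,J]\le\gamma(1-\gamma)N+t+O(s).
\]
By Lemma~\ref{lem:rigid} and \eqref{eq:lin}, some wiring $\Pi$ has $H(B_1+\Pi A_1)=O_\gamma(s+t)$. With $W=(S,B_1+\Pi A_1)$, we get
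\begin{equation}
N-H(A_1|W)=O_\gamma(s+t).\label{eq:def}
\end{equation}

\subsubsection{\underline{The Links}}

Index the wires of $\Pi$ by their $A$-ports, and write $A_1=(a_1,\ldots,a_N)$. Let $\Gamma$ be the set of exposed wires, and let $\Theta$ be the set of wires touched by an active link. The two sets are independent, and each wire lies in $\Theta$ with probability at most $6p$.

For $j\notin\Gamma$, put $\delta_j=1-H(a_j|a_1,\ldots,a_{j-1},a_\Gamma,W)\ge0$. By the chain rule, $\sum_{j\notin\Gamma}\delta_j\le N-H(A_1|W)$.

Given $W$, knowing $O_1$ is the same as knowing $a_\Gamma$. Given both, $O_2$ is an affine function of $a_{\Theta\setminus\Gamma}$ whose expected rank is $r(\Pi)-gN$. The conditional entropy of $a_{\Theta\setminus\Gamma}$ is at least $|\Theta\setminus\Gamma|-\sum_{j\in\Theta\setminus\Gamma}\delta_j$. Averaging over $\Theta$ and using \eqref{eq:def},
\[
H(O_2|O_1,S)\ge H(O_2|O_1,W)\ge r(\Pi)-gN-p\,O_\gamma(s+t).
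\]
Adding \eqref{eq:base} gives
\[
H(\Lambda V_1|S)\ge r(\Pi)+t-10\gamma s-p\,O_\gamma(s+t).
\]
This is at least $n\rho-s/10$ when $\gamma\le1/200$ and $p$ is small enough given $\gamma$.

\subsection{Proof of Theorem~\ref{thm:jam}}

From here on, symbols denote blocks of $n$ letters. All information measures are conditioned on $G$ and $\Lambda$, which are independent of the inputs.

\subsubsection{\underline{Direct}}

Fix a wiring $\Pi$, and treat $n$ channel uses as a single use. The jammer draws $V_2$ uniformly from the graph of $\Pi$, independently in each block. Encoder 1 sets $B_1=\Pi A_1$. This gives a memoryless wiretap channel with input $(A_1,E,F)$.

The receiver computes $B_1$ from $A_1$ and $A_2$ from $B_2$, so it recovers the input exactly. Under a uniform input, $S$ is independent of $V_1$, and the eavesdropper's mutual information is $r(\Pi)$. The wiretap coding theorem \cite{CK,HK} achieves the rate $3k-r(\Pi)/n$ with strong secrecy.

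\subsubsection{\underline{Converse}}

By Fano's inequality and weak secrecy,
\[
nR_1\le I(M_1;Y|M_2)-I(M_1;Z|M_2)+o(n).
\]
Given any value of $M_2$, the input $V_2$ is independent of $(M_1,X_1)$, even for a cognitive code. Fix such a value and write $M=M_1$. It suffices to show that $I(M;Y)-I(M;Z)\le3N-n\rho$.

Put $U=(A_1,B_1,E)$ and $Y'=(A_1,E+GB_1)$. Let $T$ be the set of letters in which $\Lambda\ne0$. It is a $\delta$-random set with $\delta\le\frac14$. Put $w=H(U|M,U_T)$. We claim that
\begin{equation}
H(U|M,Y')\le\tfrac23w.\label{eq:capable}
\end{equation}
In one letter, the outputs $Y'$ for $G=0$ and for $G=1$ together determine $U$. So for every input law, $Y'$ carries at least half of the entropy of $U$. This is as much as an erasure channel with erasure probability $\frac12$ carries. Replace the outputs by such erasure outputs one letter at a time, conditioning on $M$ and on all other outputs. This shows that $H(U|M,Y')\le h(\frac12)$, where $h(\alpha)$ is the entropy of $U$ given $M$ and an $\alpha$-random set of its letters. By Lemma~\ref{lem:han}, $h$ is convex with $h(1)=0$. Hence $h(\frac12)\le h(\delta)/(2-2\delta)\le\frac23w$, which proves \eqref{eq:capable}.

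For the receiver, the independence of $V_2$ and \eqref{eq:capable} give
\begin{align}
I(M;Y)&\le I(M;Y')+N-H(A_2|B_2)\nonumber\\
&\le H(A_1)+N-H(U|M)+\tfrac23w+N-H(A_2|B_2).\label{eq:bob}
\end{align}
For the eavesdropper, $\Lambda V_1$ is a function of $U_T$, so
\[
H(Z|M)\le H(U_T|M)+H(S|M,U_T)=H(U|M)-w+H(V_2)+I(U;S|M,U_T).
\]
The last term is at most $w$ and at most $H(S)-H(V_2)$. It is therefore at most $\frac13w+\frac23\big(H(S)-H(V_2)\big)$. Combining this with \eqref{eq:bob} and $H(Z)=H(S)+H(\Lambda V_1|S)$ yields
\[
I(M;Y)-I(M;Z)\le3N-\Delta-H(\Lambda V_1|S),
\]
where
\[
\Delta=\big(N-H(A_1)\big)+H(A_2|B_2)+\tfrac13\big(H(S)-H(V_2)\big).
\]
The three terms of $\Delta$ are nonnegative. Thus
\[
N-\Delta\le H(A_1)\le H(S)\le H(B_2)+3\Delta\le N+3\Delta,
\]
and \eqref{eq:hyp} holds with $s=4\Delta$. Proposition~\ref{prop:key} gives $\Delta+H(\Lambda V_1|S)\ge n\rho$, as required.

\subsection{Proof of Theorem~\ref{thm:sum}}

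\subsubsection{\underline{Direct}}

Fix a wiring $\Pi$. Encoder $j$ chooses $D_j\in\FF^N$ and draws $V_j$ uniformly subject to $B_j+\Pi A_j=D_j$. This gives a memoryless MAC with inputs $(D_1,E,F)$ and $D_2$. For all values of these inputs, $A_1$ and $B_2$ are independent and uniform. So $Z$ is uniform, and every code for this MAC has perfect secrecy with stealth.

Under uniform inputs, $H(Y)=4N+nr_0$, and the entropy of $Y$ given the inputs is $N+r(\Pi)$. The MAC coding theorem achieves the sum-rate $3k+r_0-r(\Pi)/n$.

\subsubsection{\underline{Converse}}

Let $M=(M_1,M_2,E,F)$. The receiver observes $(E,F)$, so adjoining this pair to the messages raises its mutual information by at least as much as the eavesdropper's. Hence
\[
n(R_1+R_2)\le I(M;Y)-I(M;Z)+o(n).
\]
Given $M$, the vectors $V_1$ and $V_2$ are independent. We have
\begin{align*}
I(M;Y)&\le H(E,F)+2N+nr_0-H(S|M)-H(\Lambda V_1|S,M),\\
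H(Z|M)&=H(A_1|M)+H(B_2|M).
\end{align*}
The values of $A_1+GE$ for a sequence $G$ and for its complement together determine $(A_1,E)$. Therefore
\[
H(Z)\ge H(Z|B_2)\ge H(F)+\tfrac12H(A_1,E|F)\ge H(E,F)-\tfrac12N+\tfrac12H(A_1|M).
\]
It follows that
\[
I(M;Y)-I(M;Z)\le3N+nr_0-\EE\Delta_M-H(\Lambda V_1|S,M),
\]
where $\Delta_m$ is $\frac12\big(N-H(A_1)\big)+\big(H(S)-H(B_2)\big)$, evaluated given $M=m$. Both terms are nonnegative, so \eqref{eq:hyp} holds given $M=m$ with $s=3\Delta_m$. Applying Proposition~\ref{prop:key} for each $m$ completes the proof.

\subsection{Proof of Theorem~\ref{thm:gp}}

\subsubsection{\underline{Direct}}

Each encoder uses its state to enforce $B_j+\Pi A_j=D_j$. This gives a memoryless MAC with inputs $D_1$ and $D_2$. Under uniform inputs, $I(D_1,D_2;Y)=(2N+nr_0)-(N+r(\Pi))$, so the sum-rate $k+r_0-r(\Pi)/n$ is achievable.

\subsubsection{\underline{Converse}}

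Given any message pair, $V_1$ and $V_2$ are independent and $H(A_1)=H(B_2)=N$. Proposition~\ref{prop:key} with $s=H(S)-N$ gives $H(S)+H(\Lambda V_1|S)\ge N+n\rho$. Thus $H(Y|M_1,M_2)\ge N+n\rho$. Since $H(Y)\le2N+nr_0$, Fano's inequality completes the proof.

\section{Concluding Remarks and Future Work}\label{sec:concl}

We determined the capacities of three finite two-user channels and found that each is a non-computable number. The examples cover the wiretap channel with a cooperative jammer, the cognitive and ordinary WT-MACs, and the GP-MAC with independent states. The link between wiretap and GP problems observed in \cite{GoPe} remains visible: one entropy inequality proves all three converses, and the capacities in Theorems~\ref{thm:sum} and~\ref{thm:gp} differ by the integer $2k$. Here, however, the quantity that the two problems share has no finite-letter formula.

Several questions remain. Our alphabets are very large, and the proofs say nothing about binary or Gaussian channels. The code of Theorem~\ref{thm:jam} does not provide stealth, so the cognitive WT-MAC with a stealth requirement may still have a finite-letter solution. We also do not know whether an algorithm can decide if the secrecy-capacity of a WT-MAC is positive. Finally, the entropies of multidimensional shifts of finite type are exactly the nonnegative upper semicomputable numbers \cite{HM}. It is natural to ask whether every nonnegative lower semicomputable number is the capacity of a finite memoryless network with rational parameters.

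\end{document}
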